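\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Geometrization by the Einstein flow]{Optimal transport and geometrization by the Einstein flow without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study expanding solutions of the Einstein equations foliated by closed hypersurfaces of constant mean curvature. The late slices are expected to decompose into hyperbolic pieces and a collapsed graph manifold. This was known under a priori bounds on the space-time curvature, which fail already for some homogeneous solutions. We prove the decomposition with no assumption on the curvature, under the scale-invariant form of the first order continuation condition of Klainerman and Rodnianski. For the same flows we prove, in every dimension, that the reduced volume is at least the hyperbolic volume, as conjectured by Fischer and Moncrief. The curvature bounds are replaced by the convexity of entropy along time-like optimal transport. As a by-product, we remove the lapse from the Klainerman--Rodnianski breakdown criterion.
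\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Optimal transport turns a lower Ricci bound into an inequality between volumes, in which no derivative of the metric appears. In Lorentzian signature this was discovered by McCann \cite{Mc} and by Mondino--Suhr \cite{MS}. The latter authors read the Einstein equations as a pair of opposite inequalities for the entropy of measures moving along time-like geodesics. The lower inequality holds along every optimal transport, however large the Weyl tensor is. This suggests using it in evolution problems where the curvature cannot be controlled.

We apply this idea to the long-time behaviour of the Einstein flow. Let $\Sigma$ be a closed, connected, oriented manifold of dimension $n\geq3$. A \emph{CMC flow} is a smooth Lorentzian metric
\begin{equation}\label{eq:flow}
g=-\alpha^2dt^2+h_t\quad\text{on }\Sigma\times[1,T),\qquad K:=\frac{\partial_th_t}{2\alpha},\qquad \operatorname{tr}_{h_t}K=\frac nt .
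\end{equation}
The \emph{rescaled metric} and the \emph{reduced volume} are
$$\bar h_t:=t^{-2}h_t,\qquad \cV(t):=\vol(\Sigma,\bar h_t).$$
In vacuum, $\cV$ is non-increasing. It is constant on the Milne solutions $-dt^2+t^2h$, with $h$ hyperbolic.

Fischer--Moncrief \cite{FM1,FM2} and Anderson \cite{An01} proposed that, for $n=3$, the metrics $\bar h_t$ separate $\Sigma$ into hyperbolic pieces and a collapsing graph manifold as $t\to\infty$. Anderson, Reiris \cite{Re} and Lott \cite{Lo} proved results of this kind under scale-invariant bounds on the full curvature tensor. However, Ringstr\"om \cite{Ri} showed that the pointwise curvature decay assumed by Anderson is false in general. The problem we address is whether the picture survives without any curvature bound.

\subsection{Statement of the main results}

Klainerman and Rodnianski \cite{KR} proved that a vacuum CMC flow can be continued as long as $K$ and $\nabla\log\alpha$ stay bounded. We assume the scale-invariant version of their condition:
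\begin{equation}\label{eq:KR}
\sup_{\Sigma\times[1,\infty)}t\,\big(|K|_{h_t}+|\nabla\log\alpha|_{h_t}\big)<\infty .
\end{equation}
By a \emph{graph manifold} we mean a compact $3$-manifold each of whose prime summands is a union of Seifert pieces glued along tori. A \emph{core} of a complete hyperbolic manifold of finite volume is the compact complement of disjoint horospherical neighbourhoods of its cusps.

\begin{theorem}[Theorem \ref{thm:geom}]\label{thm:geomIntro}
Let $g$ be a vacuum CMC flow on $\Sigma^3\times[1,\infty)$ satisfying \eqref{eq:KR}, and let $\beta\in(0,1)$. Every sequence $t_i\to\infty$ has a subsequence for which there exist a complete hyperbolic manifold $(H,h_H)$ of finite volume, possibly empty or disconnected, cores $H_i$ exhausting $H$, and embeddings $F_i:H_i\to\Sigma$ such that:
\begin{enumerate}
\item $F_i^*\bar h_{t_i}\to h_H$ in $C^\beta_{loc}$, and $\vol(H)\leq\lim_{t\to\infty}\cV(t)$;
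\item the complement $G_i:=\Sigma\setminus F_i(\operatorname{int}H_i)$ collapses, i.e.
$$\sup_{x\in G_i}\vol_{\bar h_{t_i}}B_{\bar h_{t_i}}(x,1)\to0;$$
\item $G_i$ is a graph manifold.
\end{enumerate}
In particular, $H\neq\emptyset$ unless $\Sigma$ is a graph manifold.
\end{theorem}

Fischer and Moncrief also conjectured that, on a hyperbolic manifold, the Milne solution minimizes the reduced volume. For $n=3$ this follows from Perelman's work. We prove it in all dimensions for flows satisfying \eqref{eq:KR}.

\begin{theorem}[Theorem \ref{thm:vol}]\label{thm:volIntro}
Let $g$ be a vacuum CMC flow on $\Sigma^n\times[1,\infty)$, $n\geq3$, satisfying \eqref{eq:KR}. If $f:\Sigma\to X$ is a continuous map to a closed oriented hyperbolic $n$-manifold, then
$$\cV(t)\geq|\deg f|\,\vol(X)\qquad\text{for all }t\geq1.$$
\end{theorem}

On finite time intervals, our regularity estimate shows that the condition on the lapse is redundant. Recall that in vacuum the slices have scalar curvature $|K|^2-n^2/t^2$.

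\begin{theorem}[Theorem \ref{thm:lapse}]\label{thm:lapseIntro}
Let $g$ be a vacuum CMC flow on $\Sigma^3\times[1,T)$, with $T<\infty$. If the scalar curvature of $h_t$ is uniformly bounded above, then $|\nabla\log\alpha|$ is uniformly bounded. Hence, in the setting of \cite{KR}, the flow extends beyond $T$.
\end{theorem}

\begin{remark}[On matter]
Suppose that $\inf\alpha>0$, which in vacuum follows from \eqref{eq:KR}. Then Theorem \ref{thm:volIntro} needs only the strong energy condition. Theorem \ref{thm:geomIntro} holds for dust, Vlasov matter, Maxwell fields and perfect fluids with $0\leq p\leq\rho$, with no pointwise bound on the density; see \eqref{eq:matter}.
\end{remark}

\begin{remark}[What is not proved]
We do not settle the unconditional conjectures. Condition \eqref{eq:KR} is a hypothesis, and one does not expect it to hold when black holes form. As in \cite{An01}, the decomposition is a \emph{weak} geometrization: we do not prove that the tori $\partial G_i$ are incompressible. Nor do we prove that the total volume of $G_i$ tends to zero.
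\end{remark}

\subsection{Outline of the argument}

Under \eqref{eq:KR} no pointwise lower bound on the Ricci curvature of the slices is available. We therefore leave the slice. We move a ball slightly to the future, and transport it optimally to an event at its original centre. Convexity of the entropy limits the loss of volume, while \eqref{eq:KR} locates the intermediate measures. The outcome is an inequality of Bishop--Gromov type on the slices and on all their local covers (Proposition \ref{prop:BG}).

This inequality has two uses. In non-collapsed regions it gives Euclidean volume growth at every small scale. A blow-up argument then bounds the harmonic radius from below (Proposition \ref{prop:reg}), and the limits turn out to be hyperbolic. In collapsed regions it gives a Margulis lemma (Corollary \ref{cor:Margulis}), which forces the simplicial volume to vanish.

For Theorem \ref{thm:volIntro} we use the transport inequality with its sharp constant. It shows that the universal cover, seen from most late events, grows no faster than hyperbolic space.

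\subsection{An example. Locally homogeneous flows}

In a locally homogeneous vacuum CMC flow the lapse depends only on $t$. If the slices have non-positive scalar curvature, the constraint equation gives $t|K|\leq n$. Hence \eqref{eq:KR} holds for every Bianchi type other than IX. For instance, the Kasner flows on $T^3$ have $\alpha=1/3$ and $t|K|=3$, and there $H=\emptyset$. The general solution of type VIII satisfies \eqref{eq:KR} as well, although it violates the curvature decay assumed in \cite{An01}, see \cite{Ri}.

\subsection{Related literature}

\subsubsection{The Einstein flow}
Anderson \cite{An01} assumes pointwise bounds on the curvature and its derivative, normalized by proper time. Lott \cite{Lo} assumes $|\mathrm{Rm}|\leq Ct^{-2}$, which implies \eqref{eq:KR}. Reiris \cite{Re} assumes bounds on Bel--Robinson energies. Flows starting near a stable negative Einstein metric are treated in \cite{AM}. Recently Mondal--Yau \cite{MY} obtained estimates without curvature bounds for data on hyperbolic $3$-manifolds whose reduced volume is almost minimal; our results involve no smallness. The criterion of \cite{KR} was improved by Wang \cite{Wa} to an integral condition in time, which still contains the lapse.

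\subsubsection{Lorentzian optimal transport}
The Jacobian inequality behind Lemma \ref{lem:OT} is classical \cite{EJK}. Its entropic form comes from \cite{Mc,MS}, and the case of transport to a point is the time-like measure contraction property of Cavalletti--Mondino \cite{CaMo}. Volume comparison relative to an observer was used by Chen--LeFloch \cite{CL}, under bounds on the full curvature. Uniform limits of vacuum metrics satisfy the strong energy condition \cite{MRS} but need not be vacuum; this is why strong convergence has to be proved in Proposition \ref{prop:thick}.

\subsubsection{Riemannian tools}
The blow-up method is due to Anderson \cite{An90} and Anderson--Cheeger \cite{AC}. Our treatment of the collapsed part is modelled on Gromov's isolation theorem \cite{Gr}; compare \cite{BBBMP}. Section \ref{sec:vol} uses the spherical volume of Besson--Courtois--Gallot \cite{BCG91,BCG95} and the segment inequality of Cheeger--Colding \cite{CC}, of which a Lorentzian version appears in \cite{GKOS}.

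\section{Preliminaries}

\subsection{CMC flows and the reduced volume}

For a metric $g=-\alpha^2dt^2+h_t$ we set
$$N:=\alpha^{-1}\partial_t,\qquad \pi:=\nabla N,\qquad \hat g:=\alpha^2dt^2+h_t .$$
Norms of space-time tensors are taken with respect to $\hat g$, and $\nabla\alpha$ always denotes the gradient along the slices. Thus $|\pi|^2=|K|^2+|\nabla\log\alpha|^2$. The metrics $g$ and $\hat g$ have the same volume measure. The \emph{strong energy condition} means that $\Ric(v,v)\geq0$ for every time-like $v$.

In a CMC flow the lapse solves
\begin{equation}\label{eq:lapse}
-\Delta_{h_t}\alpha+\big(|K|^2+\Ric(N,N)\big)\alpha=\frac n{t^2}.
\end{equation}
By the maximum principle, $\alpha\leq1$ under the strong energy condition, and $\alpha\geq n/(t^2\max_\Sigma|K|^2)$ in vacuum. So every vacuum flow satisfying \eqref{eq:KR} is $\Lambda$-bounded for some $\Lambda$, in the following sense.

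\begin{definition}
A CMC flow on $\Sigma\times[1,\infty)$ is \emph{$\Lambda$-bounded} if it satisfies the strong energy condition, $t|\pi|\leq\Lambda$ and $\alpha\geq\Lambda^{-1}$.
\end{definition}

These conditions are preserved when $g$ is replaced by the \emph{rescaled flow} $g^\lambda:=\lambda^{-2}g$, with time coordinate $t/\lambda$. The slice of $g^\lambda$ at time $1$ is $(\Sigma,\bar h_\lambda)$. Let $\mathring K$ be the trace-free part of $K$, and define
$$\cE:=|\mathring K|+|\nabla\alpha|+(1-\alpha).$$

\begin{lemma}[cf. \cite{FM1,An01}]\label{lem:mono}
In a $\Lambda$-bounded flow, $\cV$ is non-increasing. Moreover, for all $0<a<b$, the rescaled flows $g^\lambda$ satisfy
\begin{equation}\label{eq:decay}
\int_{\Sigma\times[a,b]}\big(\cE+\Ric(N,N)\big)\,d\vol\to0\qquad\text{as }\lambda\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
Set $w:=\alpha(|\mathring K|^2+\Ric(N,N))\geq0$. Then \eqref{eq:lapse} reads $\Delta\alpha=w-nt^{-2}(1-\alpha)$. Testing with $1$ and with $1-\alpha$ gives
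$$\frac n{t^2}\int_\Sigma(1-\alpha)=\int_\Sigma w\geq\int_\Sigma|\nabla\alpha|^2.$$
On the other hand $\cV'=-nt^{-n-1}\int_\Sigma(1-\alpha)\leq0$. Since $\cV(\lambda a)-\cV(\lambda b)\to0$, the Cauchy--Schwarz inequality gives \eqref{eq:decay}.
\end{proof}

Let $s\mapsto\gamma(s)$ be an affinely parametrized future time-like geodesic. Write $\dot\gamma=PN+e$ with $e\perp N$. Then
\begin{equation}\label{eq:geod}
\frac{dt}{ds}=\frac P\alpha,\qquad \frac{dP}{ds}=-K(e,e)-P\,e(\log\alpha),\qquad\text{so that}\quad\Big|\frac{d\log P}{dt}\Big|\leq2\alpha|\pi| .
\end{equation}

\subsection{The Ricci curvature of $\hat g$}

Let $A:=\hat\nabla-\nabla$ be the difference of the Levi-Civita connections of $\hat g$ and $g$. Since $\hat g=g+2N^\flat\otimes N^\flat$, the tensor $A$ is linear in $\pi$, with coefficients that are universal smooth functions of $\hat g$ and $N$. We have
\begin{equation}\label{eq:Richat}
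\widehat\Ric_{ab}=\Ric_{ab}+\hat\nabla_cA^c_{ab}-\hat\nabla_aA^c_{cb}+(A*A)_{ab},
\end{equation}
where $A*A$ is quadratic in $A$.

In Section \ref{sec:geom} we allow any matter such that
\begin{equation}\label{eq:matter}
|\Ric|\leq\Lambda\,\Ric(N,N).
\end{equation}
For $n=3$ this holds, with a universal constant, if the dominant energy condition holds and the pressures measured by $N$ have non-negative sum.

\begin{definition}
A Riemannian manifold is \emph{$\delta$-tame} if it carries a unit vector field whose covariant derivative has norm at most $\delta$, and its Ricci tensor satisfies
$$\Big|\int\langle\Ric,\varphi\rangle\Big|\leq\int\delta|\nabla\varphi|+\delta^2|\varphi|$$
for all compactly supported Lipschitz symmetric $2$-tensors $\varphi$.
\end{definition}

Multiplying lengths by $L$ turns a $\delta$-tame metric into a $\delta/L$-tame one.

\begin{lemma}\label{lem:tame}
If \eqref{eq:matter} holds and $|\pi|\leq\delta$, then $\hat g$ is $C(n,\Lambda)\delta$-tame.
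\end{lemma}

\begin{proof}
We have $|A|+|\hat\nabla N|\leq C\delta$. After an integration by parts in \eqref{eq:Richat}, it remains to estimate $\int|\Ric||\varphi|\leq\Lambda\int\Ric(N,N)|\varphi|$. For this we integrate by parts in the Raychaudhuri identity
\[\Ric(N,N)=\dv\big(\nabla_NN-(\operatorname{tr}K)N\big)+(\operatorname{tr}K)^2-|K|^2.\qedhere\]
\end{proof}

\subsection{Optimal transport to a point}

Let $(M^{n+1},g)$ be globally hyperbolic, with time separation $\tau$, and let $x\in M$. We recall some standard facts \cite{BEE,Mc}. The function $\tau$ is locally Lipschitz where it is positive. The cut locus of $x$ is a closed null subset of $I^+(x)$. Each $q\in I^+(x)$ outside it is joined to $x$ by a unique maximizing geodesic $\gamma_{xq}:[0,1]\to M$, and $\tau$ is smooth near $(x,q)$. Set
$$\Psi_s(q):=\gamma_{xq}(s),\qquad Y(q):=\dot\gamma_{xq}(1).$$
If $\mu_1$ is a probability measure with compact support in $I^+(x)$, then $\mu_s:=(\Psi_s)_\sharp\mu_1$ is the optimal interpolation from $\delta_x$ to $\mu_1$ for the cost $-\tau^p/p$, $p\in(0,1)$. The next lemma is the pointwise form of the entropy inequality
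$$\Ent(\mu_s|\vol)\leq\Ent(\mu_1|\vol)-(n+1)\log s.$$

\begin{lemma}\label{lem:OT}
Assume the strong energy condition. Then, for $s\in(0,1]$,
\begin{equation}\label{eq:MCP}
(\Psi_s)_\sharp\big(\vol\llcorner I^+(x)\big)\leq s^{-n-1}\vol .
\end{equation}
Moreover, every Lipschitz function $\phi\geq0$ with compact support in $I^+(x)$ satisfies
\begin{equation}\label{eq:divY}
\int\big(Y\phi+(n+1)\phi\big)\,d\vol\geq0 .
\end{equation}
\end{lemma}

\begin{proof}
Off the cut locus, $\Psi_s=\exp_x\circ\,s\exp_x^{-1}$ is smooth and injective. Its Jacobian is $s\,j(s)$, where $j$ is the determinant of the normal Jacobi fields along $\gamma_{xq}$ which vanish at $x$ and are orthonormal at $q$. The traced Riccati equation gives
$$(\log j)''+\tfrac1n\big((\log j)'\big)^2\leq-\Ric(\dot\gamma,\dot\gamma)\leq0.$$
So $j^{1/n}$ is concave, with $j(0)=0$ and $j(1)=1$. Hence $j(s)\geq s^n$, which proves \eqref{eq:MCP}. If $W\subset I^+(x)$ is a compact neighbourhood of the support of $\phi$, then $\int_W\phi\circ\Psi_s\leq s^{-n-1}\int\phi$, with equality at $s=1$. Differentiating at $s=1$ gives \eqref{eq:divY}.
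\end{proof}

\section{Volume comparison on the slices}

In the next statement $U$ need not be complete. Balls and their volumes refer to $h_1$.

\begin{proposition}\label{prop:BG}
Let $U$ be an $n$-manifold. Let $g=-\alpha^2dt^2+h_t$ be a metric on $U\times(\frac12,2)$ satisfying the strong energy condition, $\Lambda^{-1}\leq\alpha\leq1$ and $|\pi|\leq2\Lambda$. There is $C_0=C_0(n,\Lambda)\geq1$ such that, if $0<r\leq R\leq1/C_0$ and $B(x,C_0R)$ is relatively compact in $U$, then
\begin{equation}\label{eq:BG}
\frac{\vol B(x,R)}{R^n}\leq C_0\,\frac{\vol B(x,r)}{r^n}.
\end{equation}
\end{proposition}

\begin{proof}
Lengths measured by $h_t$ and by $h_1$ differ by at most the factor $L:=e^{2\Lambda}$. In particular, causal curves have $h_1$-speed at most $L$ with respect to $t$, and $\vol_g$ is comparable to $\vol_{h_1}\otimes dt$. Set $\theta:=2\Lambda LR$. For $C_0$ large we have $\theta<1/6$, and the set
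$$M:=I^+\big((x,1-\theta)\big)\cap\{t<1+3\theta\}$$
is relatively compact in $U\times(\frac12,2)$. It is causally convex and carries a time function, so it is globally hyperbolic.

We transport the set $E:=B(x,R)\times[1+\theta,1+2\theta]$ to the event $p:=(x,1)$. Every point of $E$ is reached from $p$ by a curve of $h_t$-speed at most $LR/\theta<\alpha$. Hence $E\subset I^+(p)$.

Let $q\in E$. By \eqref{eq:geod}, $P$ varies along $\gamma_{pq}$ by at most the factor $L$, so $dt/ds$ varies by at most the factor $\Lambda L$. The mean of $dt/ds$ is at most $2\theta$. Therefore $t(\gamma_{pq}(s))\leq1+2\Lambda L\theta s$, and
$$\Psi_s(E)\subset B(x,C_1sR)\times[1,1+C_1sR],\qquad C_1:=4\Lambda^2L^3.$$
By \eqref{eq:MCP}, the set on the right has volume at least $s^{n+1}\vol(E)$. Choosing $s=r/(C_1R)$ we obtain
$$r\,\vol B(x,r)\geq c(n,\Lambda)\,(r/R)^{n+1}R\,\vol B(x,R),$$
which is \eqref{eq:BG}.
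\end{proof}

For a $\Lambda$-bounded flow and $\lambda\geq2$, the proposition applies to $g^\lambda$, and to its lift to any cover of an open subset of $\Sigma$. On a complete manifold, doubling at small scales implies doubling at every bounded scale, by chaining balls along geodesics. This gives the first corollary.

\begin{corollary}\label{cor:doubling}
In a $\Lambda$-bounded flow, for $t\geq2$, every Riemannian cover of $(\Sigma,\bar h_t)$ satisfies
$$\vol B(y,r)\geq c(n,\Lambda,D)\,r^n\,\vol B(x,D)\qquad\text{whenever }d(x,y)\leq D,\ r\leq1.$$
\end{corollary}

\begin{corollary}[Margulis lemma]\label{cor:Margulis}
There is $\ve_0=\ve_0(n,\Lambda)\in(0,1)$ with the following property. In a $\Lambda$-bounded flow, for $t\geq2$ and $x\in(\Sigma,\bar h_t)$, the image of $\pi_1(B(x,\ve_0))$ in $\pi_1(B(x,1))$ is virtually nilpotent.
\end{corollary}

\begin{proof}
We use \cite[Corollary 11.2]{BGT}: for every $k$ there is $m$ such that a group generated by a finite symmetric set $S\ni1$ is virtually nilpotent, provided it has a finite subset $Q\supset S^m$ with $|Q^2|\leq k|Q|$.

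Let $U$ be the universal cover of $B(x,1)$, and let $\tilde x$ be a lift of $x$. Balls about $\tilde x$ of radius less than $1$ are relatively compact. Put $r:=1/(20C_0)$. By \eqref{eq:BG}, any $r$-separated subset of $\bar B(\tilde x,2r)$ has at most $k=k(n,\Lambda)$ points. Let $m$ correspond to this $k$.

Let $S_\rho$ be the finite set of deck transformations moving $\tilde x$ by at most $\rho$. Let $\Gamma$ be the group generated by $S:=S_{r/m}$, and let $Q:=\Gamma\cap S_r\supset S^m$. Choosing a maximal $r$-separated subset of $(\Gamma\cap S_{2r})\tilde x$, we see that $Q^2\subset\Gamma\cap S_{2r}$ is covered by $k$ left translates of $Q$. So $\Gamma$ is virtually nilpotent. Finally, $\pi_1(B(x,\ve_0),x)$ is generated by loops of length less than $3\ve_0$. It suffices to take $\ve_0:=r/(3m)$.
\end{proof}

\section{Geometrization by the Einstein flow}\label{sec:geom}

In this section $n=3$.

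\subsection{Regularity of non-collapsed regions}

Fix $q>4$. The \emph{harmonic radius} $r_h(x)$ of a Riemannian $4$-manifold is the supremum of the radii $r$ such that $B(x,r)$ is relatively compact and has harmonic coordinates in which
$$\tfrac12\delta_{ab}\leq g_{ab}\leq2\delta_{ab},\qquad r^{1-4/q}\|\partial g\|_{L^q}\leq1.$$
It is a $1$-Lipschitz function. We use two facts from \cite{An90,AC}. First, a pointed sequence of manifolds with $r_h$ bounded below on balls of each fixed radius subconverges to a complete limit, weakly in $W^{1,q}$ and in $C^\beta$ for $\beta<1-4/q$. Second, $r_h$ is lower semicontinuous under strong $W^{1,q}$ convergence.

\begin{proposition}\label{prop:reg}
Let $(W^4,\hat g)$ be $\delta$-tame and let $B(x,1)$ be relatively compact. Suppose that $\vol B(y,r)\geq vr^4$ for all $y\in B(x,\frac12)$ and $r\leq\frac12$. Then $r_h(x)\geq c(\delta,v,q)>0$.
\end{proposition}

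\begin{proof}
\textbf{Step 1}: blow-up.\\
Suppose that $r_h(x_i)\to0$ along a sequence of such manifolds. Let $y_i$ minimize $r_h(y)/(\frac12-d(x_i,y))$ on $B(x_i,\frac12)$, and rescale so that $r_h(y_i)=1$. The rescaled metrics $g_i$ are $\delta_i$-tame with $\delta_i\to0$. There are $R_i\to\infty$ such that $r_h\geq\frac12$ on $B(y_i,R_i)$, and $\vol B(y_i,R)\geq vR^4$ for $R\leq R_i$. A subsequence converges to a complete limit $(W_\infty,g_\infty)$ with Euclidean volume growth.

\textbf{Step 2}: the convergence is strong.\\
In a harmonic chart,
\begin{equation}\label{eq:harm}
\partial_a\big(g_i^{ab}\partial_b(g_i)_{kl}\big)=-2\Ric(g_i)_{kl}+(\partial g_i*\partial g_i)_{kl}.
\end{equation}
Let $q'$ be the conjugate exponent of $q$. For $\varphi$ supported in the chart,
$$\int|\nabla\varphi|+|\varphi|\leq C\int|\partial\varphi|+(1+|\partial g_i|)|\varphi|\leq C\|\varphi\|_{W^{1,q'}}.$$
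So tameness gives $\Ric(g_i)\to0$ in $W^{-1,q}$. The quadratic term is bounded in $L^{q/2}$, which embeds compactly in $W^{-1,q}$ because $q>4$. Hence the right-hand side of \eqref{eq:harm} subconverges strongly in $W^{-1,q}$. Since $g_i\to g_\infty$ uniformly, it follows that
$$\partial_a\big(g_i^{ab}\partial_b(g_i-g_\infty)\big)\to0\quad\text{in }W^{-1,q}.$$
The coefficients are uniformly H\"older continuous. The interior $L^q$ estimate therefore gives $g_i\to g_\infty$ in $W^{1,q}_{loc}$.

\textbf{Step 3}: the limit is Euclidean.\\
Passing to the limit in \eqref{eq:harm}, we find that $g_\infty$ is weakly Ricci flat in harmonic coordinates, hence smooth. The unit vector fields in the definition of tameness subconverge to a parallel unit field. So $g_\infty$ is locally the product of a line and a Ricci flat $3$-manifold, and is therefore flat. A complete flat manifold with Euclidean volume growth is $\R^4$. By lower semicontinuity $r_h(y_i)\to\infty$, a contradiction.
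\end{proof}

\begin{remark}\label{rem:slices}
Suppose that $\hat g=\alpha^2dt^2+h_t$, that $|\hat\nabla N|\leq\delta$ and that $r_h(x)\geq c$. In a harmonic chart at $x$ the components of $N$ are bounded in $W^{1,q}$, hence in $C^{1-4/q}$. So, in a neighbourhood of definite size, the slice through $x$ is a graph bounded in $C^{1,1-4/q}$. In the graph coordinates its metric is bounded in $C^{1-4/q}$.
\end{remark}

\subsection{The thick part}

\begin{proposition}\label{prop:thick}
Let $g$ be a $\Lambda$-bounded flow satisfying \eqref{eq:matter}, and let $\beta\in(0,1)$. Let $t_i\to\infty$ and $x_i\in\Sigma$ satisfy $\inf_i\vol_{\bar h_{t_i}}B_{\bar h_{t_i}}(x_i,1)>0$. Then $(\Sigma,\bar h_{t_i},x_i)$ subconverges in the pointed $C^\beta$ topology to a complete hyperbolic manifold.
\end{proposition}

\begin{proof}
Choose $q$ with $1-4/q>\beta$, and consider the rescaled flows $g_i:=g^{t_i}$ on $\Sigma\times(\frac12,2)$.

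\textbf{Step 1}: compactness.\\
The metrics $\hat g_i$ are uniformly tame by Lemma \ref{lem:tame}, and uniformly equivalent to $dt^2+\bar h_{t_i}$. Fix $D>0$. By Corollary \ref{cor:doubling}, the $\hat g_i$-balls of small radius $r$ centred near $B(x_i,D)\times\{1\}$ have volume at least $v(D)r^4$. After a fixed rescaling, Proposition \ref{prop:reg} gives $r_h\geq c(D)$ on $B(x_i,D)\times\{1\}$. By Remark \ref{rem:slices} and the Arzel\`a--Ascoli theorem, $(\Sigma,\bar h_{t_i},x_i)$ subconverges in $C^\beta$ to a complete manifold.

It remains to identify the limit in a harmonic chart of $\hat g_i$ centred on $\{t=1\}$. Along a subsequence, $\hat g_i\to\hat g$ and $N_i\to N$ uniformly and weakly in $W^{1,q}$. The time functions are uniformly Lipschitz, and converge uniformly to a function which we still call $t$.

\textbf{Step 2}: the convergence is strong.\\
Let $\Pi$ be the orthogonal projection onto $N^\perp$. Since $\cE$ is bounded, \eqref{eq:decay} and \eqref{eq:matter} give
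$$\alpha_i\to1,\quad\pi_i\to t^{-1}\Pi\quad\text{in }L^2,\qquad\Ric(g_i)\to0\quad\text{in }L^1.$$
So the tensors $A_i$ converge in $L^2$ to a tensor $A$, which is a universal smooth function of $(t,N,\hat g)$. By \eqref{eq:Richat} and \eqref{eq:harm}, each component of $\hat g_i$ satisfies
$$\partial_a(\hat g_i^{ab}\partial_b\hat g_i)=\partial_aB_i^a+Q_i,$$
with $B_i$ convergent in $L^2$ and $Q_i$ bounded in $L^1$. Test this equation with $\eta(\hat g_i-\hat g)$, where $\eta\geq0$ is a cut-off function. This test function tends to zero uniformly and weakly in $W^{1,2}$. We deduce that $\int\eta|\partial(\hat g_i-\hat g)|^2\to0$. We can thus pass to the limit in \eqref{eq:Richat}:
\begin{equation}\label{eq:limit}
\Ric(\hat g)_{ab}=\hat\nabla_cA^c_{ab}-\hat\nabla_aA^c_{cb}+(A*A)_{ab}.
\end{equation}

\textbf{Step 3}: the limit is hyperbolic.\\
The identity $dt=\alpha_i^{-1}\hat g_i(N_i,\cdot)$ gives $N=\hat\nabla t$ in the limit. The tensor $\hat\nabla N_i$ has components $K_i$ and $-\nabla\log\alpha_i$, so $\hat\nabla N=t^{-1}\Pi$. Consequently $\hat\Delta t=3/t$, and the right-hand side of \eqref{eq:limit} is a smooth function of $(t,dt,\hat g)$. By elliptic regularity in harmonic coordinates, $t$ and $\hat g$ are smooth.

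The equation $\hat\nabla N=t^{-1}\Pi$ now says that, locally, $\hat g=dt^2+t^2h$, where $h$ is the metric of $\{t=1\}$. The tensor $A$ is the difference tensor associated with $g_\infty:=-dt^2+t^2h$. Comparing \eqref{eq:limit} with \eqref{eq:Richat} gives $\Ric(g_\infty)=0$, that is, $\Ric(h)=-2h$. Since $h$ is three-dimensional, it is hyperbolic.
\end{proof}

\subsection{The thin part and the decomposition}

We use three known results.
\begin{itemize}
\item[(W)] There is $c_n>0$ such that, if all balls of radius $R$ in a closed Riemannian $n$-manifold have volume at most $c_nR^n$, then the manifold maps continuously to an $(n-1)$-dimensional complex with fibres of diameter at most $R$ \cite{Gu}. In particular, it has an open cover of multiplicity at most $n$ by connected sets of diameter at most $2R$.
\item[(V)] Suppose that a closed oriented $n$-manifold has an open cover of multiplicity at most $n$ by connected sets whose fundamental groups have amenable image. Then its simplicial volume is zero \cite{Gr}.
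\item[(G)] A closed oriented $3$-manifold with a hyperbolic piece in its prime and torus decomposition has positive simplicial volume \cite{Gr,So}. A compact oriented $3$-manifold with empty or toral boundary and no such piece is a graph manifold, by the geometrization theorem of Thurston and Perelman; see \cite{KL}.
\end{itemize}

\begin{theorem}\label{thm:geom}
The conclusions of Theorem \ref{thm:geomIntro} hold for every $\Lambda$-bounded flow on $\Sigma^3\times[1,\infty)$ satisfying \eqref{eq:matter}.
\end{theorem}

\begin{proof}
Distances and volumes refer to $\bar h_{t_i}$.

\textbf{Step 1}: construction of $H$.\\
Call a sequence of points $(x_i)$ \emph{thick} if $\inf_i\vol B(x_i,1)>0$. Passing to subsequences, we select thick sequences $(x_i^1),(x_i^2),\dots$ whose mutual distances tend to infinity, for as long as this is possible. By Proposition \ref{prop:thick} we may assume that each has a complete hyperbolic limit. The volumes of these limits add up to at most $\lim\cV$. The volume of a complete hyperbolic $3$-manifold has a universal positive lower bound, so the selection stops. Let $H$ be the disjoint union of the limits.

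Choose cores $H_i$ exhausting $H$ so slowly that the embeddings $F_i$ realizing the convergence are defined on the $10$-neighbourhood of $H_i$, and distort lengths there by a factor tending to $1$. This gives (1). The distance from $G_i$ to the selected points tends to infinity. If (2) failed, we could therefore select one more thick sequence. This proves (2).

\textbf{Step 2}: $G_i$ is a graph manifold.\\
Let $DG_i$ be the double of $G_i$; if $H=\emptyset$, let $DG_i:=\Sigma$. Its natural metric is $2$-bi-Lipschitz to a smooth one. By (2), the volumes of its unit balls tend to zero uniformly. For large $i$, (W) provides an open cover of $DG_i$ of multiplicity at most $3$, by connected sets of diameter less than $\ve_0$.

Let $O$ be one of these sets. Suppose first that $O$ contains a point $x$ at distance at least $2$ from $\partial G_i$. Then $O\subset B(x,\ve_0)$, and $B(x,1)$ lies in one copy of $G_i$. By Corollary \ref{cor:Margulis}, the image of $\pi_1(O)$ in $\pi_1(DG_i)$ is virtually nilpotent. Otherwise $O$ lies within distance $2$ of $\partial G_i$. It is then contained in a doubled cusp collar $T^2\times(-10,10)$, and the image of $\pi_1(O)$ is abelian.

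By (V), $DG_i$ has zero simplicial volume. A hyperbolic piece of $G_i$ would also be a piece of $DG_i$. So $G_i$ has no such piece, and (3) follows from (G).
\end{proof}

\section{The sharp lower bound for the reduced volume}\label{sec:vol}

Now $n\geq3$ is arbitrary. Let $f:\Sigma\to X$ be as in Theorem \ref{thm:volIntro}, and let $\tilde\Sigma$ be the universal cover of $\Sigma$. Let $\Phi$ be a $\pi_1(\Sigma)$-equivariant Lipschitz map from $\tilde\Sigma$ to the unit sphere of $L^2(\tilde\Sigma)$. By \cite{BCG91,BCG95}, the volume of $\Sigma$ in the metric induced by $\Phi$ is at least $\big((n-1)^2/4n\big)^{n/2}|\deg f|\vol(X)$. By the arithmetic-geometric mean inequality, for every metric on $\Sigma$,
\begin{equation}\label{eq:BCG}
\int_\Sigma|d\Phi|^n\geq\Big(\frac{n-1}2\Big)^n|\deg f|\,\vol(X),
\end{equation}
where $|d\Phi|$ is the Hilbert--Schmidt norm. We will construct $\Phi$ from the time separation.

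\begin{theorem}\label{thm:vol}
Every $\Lambda$-bounded flow satisfies $\cV(t)\geq|\deg f|\vol(X)$ for all $t\geq1$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:mono} it suffices to bound $\cV_\infty:=\lim\cV$. Fix $a>(n-1)/2$ and $Z\geq8$, and set $T:=10Z$. We work with the rescaled flow $g^\lambda$ lifted to $\tilde\Sigma$, and let $\lambda\to\infty$. The constants $C$, and those implicit in $O(\cdot)$, depend only on $n,\Lambda,a,Z$.

Write $\underline x\in\tilde\Sigma$ for the projection of an event $x$, and let $m(x)$ be the $h_1$-volume of $B(\underline x,1)\subset\tilde\Sigma$. By Corollary \ref{cor:doubling}, $m$ takes comparable values at causally related events of $\tilde\Sigma\times[1,2T]$. Moreover, the events of this slab which are causally related to $x$ fill a volume at most $Cm(x)$.

\textbf{Step 1}: most geodesics meet little shear.\\
For $x\ll q$ in $\tilde\Sigma\times[1,2T]$, set
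$$\cI(x,q):=\int_0^1\cE(\gamma_{xq}(s))\,ds+\cE(q)+\int_1^{2T}\cE(\underline q,t)\,dt,\qquad \epsilon(x):=\int\frac{\cI(x,q)}{m(x)}\,dq .$$
We integrate over the set of pairs $x\ll q$ modulo deck transformations. In doing so we may keep either point in a fundamental domain. For $s\geq\frac12$, \eqref{eq:MCP} gives
$$\iint\frac{\cE(\gamma_{xq}(s))}{m(x)}\,dx\,dq\leq2^{n+1}\iint\frac{\cE(q)}{m(x)}\,dx\,dq\leq C\int_{\Sigma\times[1,2T]}\cE .$$
For $s\leq\frac12$ we exchange the roles of $x$ and $q$. The last two terms of $\cI$ are estimated as in the second inequality above. By \eqref{eq:decay} and Fubini's theorem, there is $t_0=t_0(\lambda)\in[1,2]$ such that
\begin{equation}\label{eq:eps}
\int_{\Sigma\times\{t_0\}}\epsilon\to0\qquad\text{as }\lambda\to\infty .
\end{equation}

\textbf{Step 2}: the hyperbolic law of cosines.\\
From now on $t(x)=t_0$ and $t=t(q)\in[T,2T]$. Set
$$u:=\tau(x,q),\qquad z:=\frac{t_0^2+t^2-u^2}{2t_0t}.$$
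In a Milne solution, $z$ is the hyperbolic cosine of the distance between $\underline x$ and $\underline q$. In general $z\geq1$, since $\alpha\leq1$ implies $u\leq t-t_0$. If $z\leq Z$ then $u^2\geq t(t-4Z)>0$. So $\{z\leq Z\}$ is a compact subset of $I^+(x)$.

Along $\gamma_{xq}$ we have $|e|^2=P^2-u^2$. By \eqref{eq:geod}, $P$ varies by a bounded factor, so $P\leq C$. Writing $K=t^{-1}h_t+\mathring K$ in \eqref{eq:geod} we obtain
$$\frac d{ds}(tP)=u^2+O(\cE),\qquad\frac d{ds}\frac{t^2}2=tP+O(\cE).$$
Integrating over $[0,1]$ gives
$$P(0)=tz-t_0+O(\cI),\qquad P(1)=t-t_0z+O(\cI).$$
The differential of $u^2/2$ is $g(\dot\gamma_{xq}(0),\cdot)$ in the variable $x$, and $-g(Y,\cdot)$ in the variable $q$. So the gradient of $z$ in $x$ along the slice, measured with $\bar h:=t_0^{-2}h_{t_0}$, satisfies
\begin{equation}\label{eq:gradz}
|\nabla_xz|^2=\frac{P(0)^2-u^2}{t^2}=z^2-1+O(\cI),\qquad|\nabla_xz|\leq C .
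\end{equation}
In the variable $q$ we have $t_0t\,dz=(t-t_0z)\,dt+g(Y,\cdot)$. Therefore, up to errors $O(\cI)$,
\begin{equation}\label{eq:derivs}
Nt=1,\qquad Nz=0,\qquad Yt=t-t_0z,\qquad Yz=\frac{t_0}t(z^2-1).
\end{equation}

\textbf{Step 3}: sharp volume growth.\\
Fix a smooth function $\chi\geq0$ supported in $[T,2T]$, with $\int\chi=1$. Let $\nu_x$ be the push-forward of $\chi(t)\,\vol$ under $z(x,\cdot)$. Let $\varphi\geq0$ be Lipschitz and supported in $[2,Z]$, and put $\phi:=t\chi(t)\varphi(z)$. From \eqref{eq:divY} we subtract the identity $\int\dv\big(\phi\,(t-t_0z)N\big)=0$. Using $\dv N=n/t$ and \eqref{eq:derivs}, the terms containing $(t\chi)'$ cancel, and we find
$$\int\big[(z^2-1)\varphi'+nz\varphi\big]\,d\nu_x\geq-C\|\varphi\|_{W^{1,\infty}}\,m(x)\epsilon(x).$$
For $\varphi=(z^2-1)^{-n/2}\eta$ the integrand is $(z^2-1)^{1-n/2}\eta'$. Let $\eta$ increase linearly from $0$ to $1$ on $[2,4]$, and return to $0$ on $[4,Z]$ with derivative proportional to $(z^2-1)^{n/2-1}$. Since $\int_4^Z(z^2-1)^{n/2-1}dz\leq Z^{n-1}$, we get
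\begin{equation}\label{eq:growth}
\nu_x([1,Z])\leq2Z^{n-1}\nu_x([1,4])+Cm(x)\epsilon(x).
\end{equation}

We also need a lower bound. If $d_{h_1}(\underline x,\underline q)\leq1/C$ with $C$ large, then $(\underline q,t_0+1)\in I^+(x)$. If moreover $\cI(x,q)\leq1$, following the integral curve of $N$ from there to $q$ gives $u\geq t-t_0-2$, and so $z\leq3$. By Corollary \ref{cor:doubling} and Chebyshev's inequality,
\begin{equation}\label{eq:lower}
\nu_x([1,4])\geq m(x)\big(C^{-1}-C\epsilon(x)\big).
\end{equation}

\textbf{Step 4}: the equivariant map.\\
Let $F(z):=(z^{-a}-Z^{-a})_+$, and write $\vol=\varrho\,\vol_{h_1}\otimes dt$. For $\delta\in(0,1)$ and $y\in\tilde\Sigma$, define $\psi_x(y)\geq0$ by
$$\psi_x(y)^2:=\int\chi(t)\,F\big(z(x,(y,t))\big)^2\varrho\,dt+\delta^2\big(1-d_{h_1}(\underline x,y)\big)_+^2 .$$
Set $\Phi(x):=\psi_x/\|\psi_x\|_{L^2}$. This map is equivariant. We have $\|\psi_x\|^2\geq\delta^2m(x)/C$. By \eqref{eq:gradz}, $\Phi$ is then Lipschitz, with $|d\Phi|\leq C/\delta$.

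For a sharper estimate, note that $(z^2-1)F'(z)^2\leq a^2(F+Z^{-a})^2$ on $[1,Z]$. The Cauchy--Schwarz inequality and \eqref{eq:gradz} give
$$\|\nabla_x\psi_x\|_{L^2}\leq a\|F\|_{L^2(\nu_x)}+aZ^{-a}\nu_x([1,Z])^{1/2}+C\big(\delta+\epsilon(x)^{1/2}\big)m(x)^{1/2}.$$
On the other hand,
$$\|\psi_x\|_{L^2}\geq\|F\|_{L^2(\nu_x)}\geq(4^{-a}-8^{-a})\,\nu_x([1,4])^{1/2}.$$
Since $|d\Phi|\leq\|\nabla_x\psi_x\|/\|\psi_x\|$, the estimates \eqref{eq:growth} and \eqref{eq:lower} yield, wherever $\epsilon(x)$ is small enough,
$$|d\Phi|(x)\leq a+c_aZ^{\frac{n-1}2-a}+C\big(\delta+\epsilon(x)^{1/2}\big).$$
Here $c_a$ depends only on $a$.

We apply \eqref{eq:BCG} with the metric $\bar h$, whose volume tends to $\cV_\infty$. By \eqref{eq:eps} and the uniform bound on $|d\Phi|$, letting $\lambda\to\infty$ gives
$$\Big(\frac{n-1}2\Big)^n|\deg f|\vol(X)\leq\big(a+c_aZ^{\frac{n-1}2-a}+C\delta\big)^n\,\cV_\infty .$$
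We conclude by letting $\delta\to0$, then $Z\to\infty$, and finally $a\downarrow(n-1)/2$.
\end{proof}

\appendix
\section{A breakdown criterion without the lapse}

The theorem of \cite{KR} concerns a vacuum CMC flow on $\Sigma^3\times[1,T)$, $T<\infty$, where $\Sigma$ carries no metric of non-negative scalar curvature. It states that the flow extends beyond $T$ if $|K|+|\nabla\log\alpha|$ is bounded. Theorem \ref{thm:lapseIntro} thus reduces to the next statement, which holds for every $\Sigma$.

\begin{theorem}\label{thm:lapse}
Let $g$ be a vacuum CMC flow on $\Sigma^3\times[1,T)$, with $T<\infty$. If $|K|$ is bounded, then so is $|\nabla\log\alpha|$.
\end{theorem}

\begin{proof}
The constants $C,c>0$ depend only on $h_1$, $T$ and $\sup|K|$. By \eqref{eq:lapse}, $c\leq\alpha\leq1$ and $|\Delta_{h_t}\alpha|\leq C$. The metrics $h_t$ are uniformly equivalent to $h_1$. The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, applied in a fixed atlas, gives
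\begin{equation}\label{eq:DG}
\|\alpha(\cdot,t)\|_{C^{\beta_0}(\Sigma,h_1)}\leq C\qquad\text{for some }\beta_0\in(0,1)\text{ and all }t<T.
\end{equation}
Let $T_1:=(1+T)/2<T'<T$, and let $L:=\max_{\Sigma\times[1,T']}|\pi|$. We must bound $L$ independently of $T'$. We may assume that $L$ is large, and in particular that the maximum is attained after time $T_1$.

\textbf{Step 1}: reflection at time $T'$.\\
For small $\ve>0$, let $\theta$ be a smooth concave function on $(1,2T'-1)$ which equals $T'-|s-T'|$ for $|s-T'|\geq\ve$. Consider
$$\check g:=\alpha(\cdot,\theta(s))^2ds^2+h_{\theta(s)}.$$
We claim that $\check g$ is $CL$-tame if $\ve$ is small enough. Its unit normal field $\check N$ satisfies $|\check\nabla\check N|\leq L$ and $|\dv\check N|\leq C$. For a compactly supported tensor $\varphi$, the divergence theorem applied to $|\varphi|\check N$ gives
$$J:=\sup_s\int_{\Sigma\times\{s\}}|\varphi|\leq\int|\check\nabla\varphi|+C|\varphi| .$$
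Outside the layer $\{|s-T'|<\ve\}$, the metric $\check g$ is locally isometric to $\hat g$. There we integrate by parts in \eqref{eq:Richat}, and the boundary terms are at most $CLJ$. Inside the layer we have $|\Ric(\check g)|\leq C|\theta''|+C'$, where $C'$ depends on $T'$ but not on $\ve$. Since $\int|\theta''|=2$, the layer contributes at most $2(C+C'\ve)J$ to $\int\langle\Ric(\check g),\varphi\rangle$. The claim follows.

\textbf{Step 2}: the gradient estimate.\\
The metric $\check g$ is uniformly equivalent to $ds^2+h_1$, so its balls of small radius $r$ have volume at least $cr^4$. Proposition \ref{prop:reg} with $q=8$, applied to $L^2\check g$, shows that $\check g$ has $r_h\geq c/L$ on $\Sigma\times[T_1,T']$.

Let $t\in[T_1,T'-\ve]$. By Remark \ref{rem:slices}, every point of $(\Sigma,L^2h_t)$ is the centre of a chart of radius $c$ in which the metric is bounded in $C^{1/2}$. In such a chart, $|\Delta_{L^2h_t}\alpha|\leq CL^{-2}$, and the oscillation of $\alpha$ is at most $CL^{-\beta_0}$ by \eqref{eq:DG}. The Schauder estimate for equations in divergence form \cite[Theorem 8.32]{GT} gives
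$$L^{-1}|\nabla\alpha|_{h_t}\leq C(L^{-\beta_0}+L^{-2}).$$
Letting $\ve\to0$, we obtain $L\leq C+CL^{1-\beta_0}$. Hence $L$ is bounded.
\end{proof}

\end{document}
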